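\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{example}{Example}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}

\title[Tail asymptotics without monotonicity]{Tail asymptotics for Brownian networks without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Semimartingale reflecting Brownian motions (SRBMs) in the orthant are the heavy-traffic models of multiclass queueing networks. In general they are not monotone in their input. We prove that the stationary tail of every SRBM has an exponential rate of decay, which we express through partially saturated networks. A large deviation principle holds whenever this rate is positive. We then settle the conjecture of Avram, Dai and Hasenbein that the rate function is the one suggested by Schilder's theorem: it is true up to dimension three and false in every higher dimension. In dimension four we also construct an SRBM which has a stationary distribution, although its fluid model is unstable, and this distribution has no exponential moment.
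\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a stationary reflecting Brownian motion on the half-line, with drift $\mu<0$ and variance $\Sigma$. It models the workload of a $GI/GI/1$ queue in heavy traffic, and
\begin{equation}\label{one}
\lim_{x\to\infty}\frac1x\log\P(Z>x)=-\theta^*,\qquad \theta^*=2|\mu|/\Sigma .
\end{equation}
Lelarge \cite{Le} carried the corresponding estimate for the single server queue over to the monotone-separable networks of Baccelli and Foss \cite{BF1}. He obtained the decay rate from the saturated network. Both his upper and his lower bound rest on monotonicity, which multiclass networks do not have.

We study the same question for the heavy-traffic models of multiclass networks, the semimartingale reflecting Brownian motions (SRBMs) in an orthant \cite{W1}. For a general reflection matrix, one input can produce several trajectories. Comparison arguments and the contraction principle are then both unavailable. Avram, Dai and Hasenbein \cite{ADH} conjectured in 2001 that the formula suggested by the contraction principle nevertheless always gives the stationary large deviations. We prove three results.
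\begin{enumerate}
\item The limit in \eqref{one}, for $|Z|$, exists for every stationary SRBM in every dimension. When $\theta^*>0$, a full large deviation principle (LDP) holds. The rate function is built from networks in which some of the stations are saturated (Theorem \ref{main}).
\item The conjecture of \cite{ADH} is true in dimensions $d\le3$ and false in all dimensions $d\ge4$ (Theorem \ref{adh}).
\item From dimension four on, a stationary SRBM can have $\theta^*=0$ and an unstable fluid model (Theorem \ref{heavy}). So Gaussian input can produce heavy tails, which cannot happen in a monotone-separable network \cite{BF2}.
\end{enumerate}

Section \ref{s2} sets up the model and states the general theorems. Section \ref{s3} applies them to dimensions three and four and discusses earlier work. The general theorems are proved in Section \ref{s4}.

\section{Tail asymptotics for Brownian networks}\label{s2}

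The data are a drift $\mu\in\R^d$, a positive definite matrix $\Sigma$, and a $d\times d$ matrix $R$ with columns $R^i$. We assume that $R$ is \emph{completely-$\mathcal S$}: each principal submatrix $R_{KK}$ maps some positive vector to a positive vector. We write $|\cdot|$ for the Euclidean norm, $\|v\|^2=v\cdot\Sigma^{-1}v$, and $\1=(1,\dots,1)$. The constants $c,C>0$ may change from line to line.

Let $z\in\R^d_+$ and let $x$ be a continuous path with $x(0)=0$. A pair $(\phi,\eta)$ of continuous paths solves the \emph{Skorokhod problem} with input $x$ if
\[
\phi=z+x+R\eta\in\R_+^d,\qquad \eta(0)=0,
\]
and each $\eta_i$ is nondecreasing and increases only when $\phi_i=0$. If $x(t)=\mu t$, we call $\phi$ a \emph{fluid path}. An SRBM is an adapted solution $(Z,Y)$ whose input $X$ is a Brownian motion in the underlying filtration, with drift $\mu$ and covariance $\Sigma$. We use three known facts.
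\begin{itemize}
\item[(F1)] From each $z$ an SRBM exists, and the law $\P_z$ of $(Z,Y)$ is unique. The process $Z$ is Feller and strong Markov \cite{TW}.
\item[(F2)] On any interval, the oscillations of $\phi$ and $\eta$ are at most $C$ times that of $x$, where $C$ depends only on $R$ \cite{BE,W2}.
\item[(F3)] The transpose of $R$ is completely-$\mathcal S$. Almost surely, $dY$ does not charge the set of times at which two coordinates of $Z$ vanish \cite{RW}.
\end{itemize}
Put $K(z)=\{i:z_i=0\}$ and $F_K=\{v\in\R^d:v_i=0\text{ for }i\in K\}$. The next lemma follows directly from (F2) and the Arzel\`a--Ascoli theorem.

\begin{lemma}\label{closed}
If initial points converge and inputs converge uniformly on $[0,T]$, then any corresponding sequence of solutions is relatively compact, and its limit points solve the limiting problem. If $x$ is absolutely continuous, so is every solution. In that case, at almost every time, $|\dot\phi|+|\dot\eta|\le C|\dot x|$, $\dot\phi\in F_{K(\phi)}$, and $\dot\eta$ is supported on $K(\phi)$.
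\end{lemma}

\begin{example}
Generalized Jackson networks lead to $M$-matrices $R$, for which the solution is unique. By contrast, take
\begin{equation}\label{spiral}
R=\begin{pmatrix}1&3&0\\0&1&3\\3&0&1\end{pmatrix},\qquad z=0,\qquad x(t)=-t\1 .
\end{equation}
Then $\phi\equiv0$ is a solution, and so are paths that spiral away from the origin \cite{BE}.
\end{example}

\subsection{Saturated networks and the cost of a path}

For $K\subset\{1,\dots,d\}$, the \emph{$K$-network} is obtained by saturating the stations outside $K$. That is, for $i\notin K$ we drop the constraint $\phi_i\ge0$ and set $\eta_i=0$. Its state space is $E_K=\{z:z_i\ge0\text{ for }i\in K\}$, and its law is denoted by $\P^K_z$. It is strong Markov and invariant under translations by $F_K$. It agrees with the SRBM until a coordinate outside $K$ vanishes (see the Appendix). Fact (F2) and Lemma \ref{closed} hold for it as well.

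Let $D$ be the closed ball of radius $1/4$ centred at $\1$. The cost of moving with velocity $v\in F_K$ is
\begin{equation}\label{LK}
L_K(v)=\inf_{t\ge1}\Big\{-\frac1t\log\inf_{z\in D}\P_z^K\big(Z(t)\in D+tv\big)\Big\}.
\end{equation}
For a continuous path $\phi:[0,T]\to\R^d_+$, set
\[
I_T(\phi)=\int_0^TL_{K(\phi(t))}(\dot\phi(t))\,dt
\]
if $\phi$ is absolutely continuous with square integrable derivative, and $I_T(\phi)=\infty$ otherwise. The cost suggested by Schilder's theorem is instead
\[
I^0_T(\phi)=\inf\Big\{\frac12\int_0^T\|\dot x-\mu\|^2dt:\ \phi\text{ is a solution with input }x\Big\}.
\]
Write $\bar Z^n(t)=Z(nt)/n$, where $n$ is a large real number.

\begin{theorem}\label{paths}
Each $L_K$ is continuous, and $0\le L_K(v)\le C(1+|v|^2)$. The sets $\{\phi:|\phi(0)|\le M,\ I_T(\phi)\le M\}$ are compact in the uniform topology, and $I_T\ge I_T^0$. If $z_n\to z$, then under $\P_{nz_n}$ the paths $\bar Z^n$ satisfy an LDP on $[0,T]$ with speed $n$. The rate function is $I_T(\phi)$ if $\phi(0)=z$, and $\infty$ otherwise.
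\end{theorem}

In particular, from every point there is a path of zero cost on $[0,\infty)$, and every such path is a fluid path.

Call a square matrix $A$ \emph{rigid} if it is invertible and if, for every $y\ge0$, the Skorokhod problem with matrix $A$, initial point $0$ and input $-tAy$ has only the solution $\phi\equiv0$. The empty matrix is rigid by convention.

\begin{lemma}\label{rigid}
Let $J\subset K$ with $R_{JJ}$ rigid, and let $y\ge0$ be supported on $J$. Then $L_K(v)\le\frac12\|v-\mu-Ry\|^2$ for all $v\in F_K$.
\end{lemma}

\subsection{Stability and tail asymptotics}

Define
\[
V(z)=\inf\{I_T(\phi):T>0,\ \phi(0)=0,\ \phi(T)=z\},\qquad \theta^*=\min_{z\ge0,\,|z|=1}V(z).
\]
Rescaling space and time together shows that $V$ is homogeneous of degree one. Concatenating paths gives
\begin{equation}\label{sub}
V(\phi(T))\le V(\phi(0))+I_T(\phi).
\end{equation}
Applied to segments run at unit speed, \eqref{sub} shows that $V$ is Lipschitz.

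\begin{theorem}\label{main}
Every stationary distribution $\pi$ of an SRBM satisfies
\[
\lim_{x\to\infty}\frac1x\log\pi(|z|>x)=-\theta^*,
\]
and $\liminf_n n^{-1}\log\pi(nO)\ge-\inf_OV$ for all relatively open $O\subset\R_+^d$. If $\theta^*>0$, then also $\limsup_n n^{-1}\log\pi(nF)\le-\inf_FV$ for all closed $F$. Moreover, the following are equivalent:
\begin{enumerate}
\item[(a)] $\theta^*>0$;
\item[(b)] there is a stationary distribution with $\int e^{\gamma|z|}\pi(dz)<\infty$ for some $\gamma>0$;
\item[(c)] every path of zero cost on $[0,\infty)$ tends to $0$.
\end{enumerate}
\end{theorem}

We shall twice need the following form of the drift criterion of \cite{MT}.

\begin{lemma}\label{foster}
Let $\Psi\ge0$ be a Borel function of polynomial growth. Suppose that for $|z|\ge M$ there are bounded stopping times $\tau_z\ge1$, measurable in $z$, such that $\E_z\Psi(Z(\tau_z))\le\Psi(z)-c\,\E_z\tau_z$. Then a stationary distribution exists.
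\end{lemma}

\begin{proof}
Set $\tau_z=1$ for $|z|<M$; there the inequality holds with an additional constant. Iteration gives stopping times $\sigma_k$. Summing up to the first $\sigma_k\ge t$ yields
\[
ct\le\Psi(z)+C\,\E_z\#\{k:\sigma_k<t,\ |Z(\sigma_k)|<M\}.
\]
After each time counted here, $Z$ stays in a fixed ball for one unit of time with probability at least $1/2$. Hence the mean occupation measures, divided by $t$, have a nonzero vague limit point $\nu$. The Feller property gives $\nu P_s\le\nu$ for the semigroup $P_s$. The two masses are equal, so $\nu$ is invariant.
\end{proof}

\section{A case study: dimensions three and four}\label{s3}

Define $V^0$ in the same way as $V$, with $I^0$ in place of $I$. Then $V^0\le V$. Conjecture 4.1 of \cite{ADH} states that whenever an SRBM has a stationary distribution $\pi$, the measures $\pi(n\,\cdot)$ satisfy an LDP with rate function $V^0$. Recall that a $P$-matrix is a matrix whose principal minors are all positive; such a matrix is completely-$\mathcal S$.

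\begin{theorem}\label{adh}
The conjecture holds for $d\le3$. For every $d\ge4$, there is an SRBM such that $R$ is a $P$-matrix, all fluid paths tend to $0$, and
\[
\lim_{x\to\infty}\frac1x\log\pi(z_4>x)<-\inf\{V^0(z):z_4>1\}.
\]
\end{theorem}

\begin{theorem}\label{heavy}
For every $d\ge4$, there is an SRBM which has a stationary distribution and a nonconstant periodic fluid path, and for which $\theta^*=0$.
\end{theorem}

It is enough to construct the examples for $d=4$, since one can append independent stable one-dimensional processes.

\subsection{The conjecture up to dimension three}

\begin{lemma}\label{two}
Every $P$-matrix of order one or two is rigid.
\end{lemma}

\begin{proof}
Order one is classical. In order two, rescale the columns of $A$ so that its diagonal entries are $1$. Its other entries then satisfy $r_{12}r_{21}<1$. Let $(\phi,\eta)$ be a solution, and put $w=A^{-1}\phi=\eta-ty$ and $\bar w_i=\max_{[0,T]}w_i\ge0$.

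Suppose that $\bar w_1>0$. At the first time when this maximum is attained, $\phi_1=0$. At that time $w_1=-r_{12}w_2$ and $(1-r_{12}r_{21})w_2=\phi_2\ge0$. So in all cases $\bar w_1\le r_{12}^-\bar w_2$, and likewise $\bar w_2\le r_{21}^-\bar w_1$. Since $r_{12}^-r_{21}^-<1$, we get $w\le0$. Choose $a>0$ with $a^TA>0$. Then $a\cdot\phi=a^TAw\le0$, so $\phi\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adh} for $d\le3$]
We use the known classification in these dimensions: if the SRBM has a stationary distribution, that is, if it is positive recurrent, then $R$ is invertible, $y^0=-R^{-1}\mu>0$, and all fluid paths tend to $0$. See \cite{HR,EBY,BDH} and the summary in \cite{Br}. Thus (c) holds in Theorem \ref{main}, and it remains to prove $V\le V^0$.

\emph{Step 1: $\det R>0$.} For $0\le s\le1$, let $\Phi_s(w)=w^+-((1-s)R+sI)w^-$. If $\Phi_s(w)=0$ and $J=\{i:w_i<0\}$ is nonempty, then $((1-s)R_{JJ}+sI)w_J^-=0$, which contradicts (F3). So these homogeneous maps vanish only at $0$. Since $\Phi_1$ is the identity, $\Phi_0$ has degree one.

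A solution of $\Phi_0(w)=\mu$ gives the fluid path $tw^+$. Hence $w^+=0$, and the only solution is $w=-y^0$. Near this point $\Phi_0(w)=Rw$, so $\det R>0$.

\emph{Step 2: reduction to an axis.} Let $(\phi,\eta)$ be a solution with an absolutely continuous input $x$ of finite cost. It suffices to show that, almost everywhere,
\begin{equation}\label{ae}
(V\circ\phi)'\le\tfrac12\|\dot x-\mu\|^2=\tfrac12\|\dot\phi-\mu-R\dot\eta\|^2 .
\end{equation}
By \eqref{sub}, $(V\circ\phi)'\le L_K(\dot\phi)$ almost everywhere, where $K=K(\phi)$. Lemmas \ref{rigid} and \ref{two} then give \eqref{ae} where $|K|\le1$. Where $\phi=0$, the left side vanishes.

The only remaining case is $d=3$ and $|K|=2$, say $K=\{1,2\}$. There $\dot\phi=se_3$ and $(V\circ\phi)'=sV(e_3)$. So we must prove that
\[
V(e_3)\le\lambda:=\inf_{s>0,\ y_1,y_2\ge0}\frac{Q(s,y)}s,\qquad Q(s,y)=\tfrac12\|se_3-\mu-y_1R^1-y_2R^2\|^2 .
\]

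\emph{Step 3: the cheapest way along the axis.} The function $Q$ has no zero on the closed cone $s,y_1,y_2\ge0$, since a zero would give a second solution of $\Phi_0(w)=\mu$. By (F3), $|se_3-y_1R^1-y_2R^2|\ge c(s+|y|)$ on this cone. Hence the infimum is attained at some $(s,y)$, and $\lambda>0$.

Suppose that $y_1,y_2>0$, and put $p=\Sigma^{-1}(se_3-\mu-y_1R^1-y_2R^2)$. The first-order conditions are $p\cdot R^1=p\cdot R^2=0$ and $p_3=\lambda$. Therefore
\[
2\lambda s=p\cdot\Sigma p=\lambda s-p\cdot\mu ,
\]
so $p\cdot\mu<0$. As $\mu=-Ry^0$, this gives $p\cdot R^3>0$. From $p^TR=(p\cdot R^3)e_3^T$ we obtain
\[
0<p_3=(p\cdot R^3)\,\frac{\det R_{KK}}{\det R}.
\]
By Step 1, $R_{KK}$ is a $P$-matrix.

Thus, in every case, the support $J$ of $y$ has $R_{JJ}$ rigid. Moving from the origin along the axis and using Lemma \ref{rigid}, we find $sV(e_3)\le L_K(se_3)\le Q(s,y)=\lambda s$.
\end{proof}

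\subsection{A network with a different exponent}

The idea is to use a stable block of three stations which becomes the spiral \eqref{spiral} while a fourth queue is building up.

\begin{proof}[Proof of Theorem \ref{adh} for $d=4$]
Let $B$ be a standard Brownian motion in $\R^4$, let $b=(3,0,10)$, and let $\eps>0$ be small. Define
\begin{gather*}
X_j(t)=-t+B_j(t)+b_j(B_4(t)-t)\quad(j\le3),\\
X_4(t)=B_4(t)-\tfrac t2-\eps\sum_{j\le3}X_j(t),\\
R=\begin{pmatrix}1&3&0&0\\0&1&3&0\\3&0&1&0\\-4\eps&-4\eps&-4\eps&1\end{pmatrix}.
\end{gather*}
The covariance is nondegenerate and $R$ is a $P$-matrix. The first three coordinates form an SRBM with drift $-(4,1,11)$, which does not depend on $\eps$. With $S(z)=z_1+z_2+z_3$,
\begin{equation}\label{W}
d\big(Z_4+\eps S(Z)\big)=dB_4-\tfrac12dt+dY_4 .
\end{equation}

\emph{Stability.} Along a fluid path $\dot\eta_2\le1$, so $\dot\phi_1\le-1$ while $\phi_1>0$. Hence $\phi_1$ eventually stays at $0$. From then on $\dot\eta_1=4-3\dot\eta_2$, and
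\[
\dot\phi_2=-1+\dot\eta_2+3\dot\eta_3,\qquad\dot\phi_3=1-9\dot\eta_2+\dot\eta_3 .
\]
At almost every time with $\phi_2>0$, we have $\dot\phi_3\ge1$, hence $\phi_3>0$ and $(\dot\phi_2,\dot\phi_3)=(-1,1)$. If $\phi_2=0<\phi_3$, then $(\dot\phi_2,\dot\phi_3)=(0,-8)$. So $2\phi_2+\phi_3$ reaches $0$ and stays there, and by \eqref{W} so does $\phi_4$.

Theorem \ref{main} therefore gives a stationary distribution $\pi$ and $\theta^*>0$. Its upper bound for the three-dimensional block, together with its lower bound for $\pi$, gives
\[
V\ge\gamma S,\qquad\text{with $\gamma>0$ independent of $\eps$.}
\]
Fix $\eps<\min(\gamma/3,1/370)$.

\emph{The conjectured exponent.} Replace $B(t)$ by $te_4$ on $[0,2]$, which costs $1$. The first three inputs become $-t$, and $\phi(t)=te_4/2$ is a solution. So $V^0(e_4)\le1$, and by homogeneity $\inf\{V^0(z):z_4>1\}\le1$.

\emph{The true exponent.} For $j\le3$, define vectors $p^j$ and a concave function $f$ by
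\[
p^j\cdot z=a\big(z_4+\eps S(z)\big)+\eps\big(4z_j-S(z)\big),\qquad f(z)=\min_{j\le3}p^j\cdot z .
\]
Note that $p^j\cdot R^j=0$. Let $H(p)=\mu\cdot p+\frac12p\cdot\Sigma p$. For $a=1$,
\[
H(p^j)=-\eps+\tfrac12\eps^2\big(11+(4b_j-13)^2\big)\le-\eps+370\eps^2<0 .
\]
Fix $a\in(1,2)$ such that $H(p^j)\le0$ for $j=1,2,3$.

Let $g(z)$ be the average of those $p^j$ that attain the minimum in $f(z)$. By convexity, $H(g)\le0$. The smooth concave functions $-\delta\log\sum_je^{-p^j\cdot z/\delta}$ tend to $f$ as $\delta\to0$, and their gradients tend boundedly to $g$. It\^o's formula in the $\{1,2,3\}$-network thus gives
\[
f(Z(t))-f(Z(0))\le\int_0^tg(Z)\cdot dX+\sum_{j\le3}\int_0^tg(Z)\cdot R^j\,dY_j .
\]
By (F3), $g(Z)=p^j$ for $dY_j$-almost every time, so the last sum is zero. Since $H(g)\le0$, it follows that $\E\exp\{f(Z(t))-f(Z(0))\}\le1$. Chebyshev's inequality and the lower bound of Theorem \ref{paths} now give
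\[
I_T(\phi)\ge f(\phi(T))-f(\phi(0))\qquad\text{if }\phi_4>0\text{ on }[0,T].
\]
On the face $z_4=0$ we have $f\le3\eps S\le V$. Splitting a path from $0$ to $z$ at its last visit to this face yields $V(z)\ge f(z)\ge az_4$. By Theorem \ref{main} and homogeneity, $x^{-1}\log\pi(z_4>x)$ converges to a limit which is at most $-a<-1$.
\end{proof}

\subsection{A stable network with a heavy tail}

Here three stations pass a workload $m$ around a cycle without loss at the fluid level. A fourth station, which is critically loaded during one third of the cycle, removes an amount of order $\sqrt m$ at each turn.

\begin{proof}[Proof of Theorem \ref{heavy}]
Let $B$ be a standard Brownian motion in $\R^4$, $\xi_i(t)=B_i(t)-t$ and $\kappa=1/4$. With $U=Z_2+\kappa Z_4$, consider
\begin{equation}\label{sys}
\begin{aligned}
dZ_1&=d\xi_1+dY_1+2dY_2,&\qquad dU&=d\xi_2+dY_2+2dY_3,\\
dZ_3&=d\xi_3+dY_3+2dY_1,& dZ_4&=d\xi_4+dY_4+dY_1 .
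\end{aligned}
\end{equation}
The rows of $R$ are $(1,2,0,0)$, $(-\kappa,1,2,-\kappa)$, $(2,0,1,0)$ and $(1,0,0,1)$. Every principal submatrix has positive row sums, so $R$ is completely-$\mathcal S$.

\emph{Step 1: fluid paths.} Let $|\phi(0)|\le1$. Since $\dot\eta_1\le1$, the coordinate $\phi_4$ is nonincreasing. As long as $\phi_4>0$ we have $\eta_1(t)\ge t-1$. This implies, in turn, that $\phi_3(t)\ge t-2$, that $\eta_3\le C$, that $\eta_2(t)\ge t-C$, and that $\phi_1(t)\ge2t-C$. The last bound stops $\eta_1$. Hence $\phi_4$ vanishes after a bounded time.

From then on, $\min_{j\le3}\phi_j$ decreases at unit rate while it is positive, so it too vanishes after a bounded time. Read the indices $1,2,3$ cyclically. The times with $\phi_j=\phi_{j+1}=0<\phi_{j+2}$ form a null set, because they would require $\dot\eta_j=-1$. When only $\phi_j$ vanishes, $\dot\eta_j=1$, $\dot\phi_{j+1}=-1$ and $\dot\phi_{j+2}=1$. So $m=\phi_1+\phi_2+\phi_3$ is constant and bounded by $C$. If $m>0$, the path goes round the triangle with vertices $me_1,me_2,me_3$, with period $3m$.

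In particular, there is only one fluid solution $(\psi,\eta)$ from $o=(\frac12,\frac12,0,0)$, and $\psi$ is periodic. It reaches the faces $1$, $2$, $3$ at times $\frac12,\frac32,\frac52$ and returns to $o$ at time $3$. By uniqueness it has zero cost, so $\theta^*=0$ by Theorem \ref{main}. It remains to find a stationary distribution.

\emph{Step 2: one turn.} Let $G(z)=z_1+z_2+\kappa z_4-2z_3$. By \eqref{sys},
\begin{equation}\label{G}
G(Z(t))=G(Z(0))+(B_1+B_2-2B_3)(t)+3(Y_2-Y_1)(t).
\end{equation}
Let $\mathcal C=\{z\ge0:|z-G(z)o|\le\delta G(z)\}$. Start from $z\in\mathcal C$ with $m=G(z)$ large. Define successively the first zero $\tau_1$ of $Z_1$, the next zero $\tau_2$ of $Z_2$, the next zero $\tau_3$ of $Z_3$, and the next time $\tau_4$ at which $Z_1=Z_2$. Cap all four times at $4m$. Write $h[s,t]=h(t)-h(s)$.

Fix a small $\eps>0$. Let $\Omega$ be the event on which, during $[0,4m]$, the pair $(Z,Y)$ stays within $\eps m$ of $m(\psi,\eta)(\cdot/m)$, and
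\[
|B_i[s,t]|\le m^{1/4}+(t-s)/100\qquad\text{for all }i\text{ and }s\le t .
\]
If $\delta$ is small enough, Lemma \ref{closed} and Gaussian estimates show that $\P(\Omega^c)$ decays faster than any power of $m$. On $\Omega$, the ratios $\tau_j/m$ are within $C\eps$ of $\frac12,\frac32,\frac52,3$. Also $Y_2(\tau_2)=0$, and $Y_3$ is constant on $[\tau_2,\tau_3]$.

We write $\approx$ for equality up to $O(m^{1/4})$ on $\Omega$, and check the following in order.
\begin{enumerate}
\item[(i)] $Z_3(\tau_1)\approx0$ and $Z_1(\tau_2)\approx0$. Indeed, $Z_3$ on $[0,\tau_1]$ and $Z_1$ on $[\tau_1,\tau_2]$ are one-dimensional reflections of $\xi_3$ and $\xi_1$, started below $\delta m$.
\item[(ii)] $Y_3[\tau_1,\tau_3]\approx0$. For $t\in[\tau_1,\tau_2]$ we have $Y_1(t)\ge-\xi_1[\tau_1,t]$, so $Z_3(t)\ge(\xi_3-2\xi_1)[\tau_1,t]$. This is positive once $t-\tau_1\ge Cm^{1/4}$. Before that time, use (F2).
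\item[(iii)] $Y_1[\tau_2,\tau_4]\approx0$. For $t\in[\tau_2,\tau_3]$ we have $Y_2(t)\ge(-\xi_2+\kappa\xi_4)[\tau_2,t]$, so $Z_1(t)\ge(\xi_1-2\xi_2+2\kappa\xi_4)[\tau_2,t]$. This has drift $1/2$, and we conclude as in (ii). On $[\tau_3,\tau_4]$, $Z_1$ is of order $m$.
\item[(iv)] $Z_3\approx0$ and $Z_4\approx0$ throughout $[\tau_3,\tau_4]$. This follows from (iii) as in (i), since $Z_3(\tau_3)=0$ and $Z_4(\tau_2)\le\eps m$.
\item[(v)] $Z_2(\tau_3)\approx0$. If $s$ is the last zero of $Z_2$ up to $\tau_3$, then $Z_2(\tau_3)\le(\xi_2-\kappa\xi_4)[s,\tau_3]$, which has negative drift.
\item[(vi)] $Y_2[\tau_3,\tau_4]\approx0$. On this interval $U(t)\ge(\xi_2-2\xi_3)[\tau_3,t]$, and $Z_2\approx U$ by (iv). We conclude as in (ii).
\end{enumerate}
By (iv), $Z(\tau_4)\in\mathcal C$ on $\Omega$. Now use \eqref{sys} for $Z_1$ on $[\tau_1,\tau_2]$, for $U$ on $[\tau_2,\tau_3]$, and for $Z_3$ on $[\tau_1,\tau_3]$:
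\begin{gather*}
Y_1(\tau_4)\approx-\xi_1[\tau_1,\tau_2],\qquad Y_2(\tau_4)\approx-\xi_2[\tau_2,\tau_3]-\kappa Z_4(\tau_2),\\
2Y_1(\tau_4)\approx-\xi_3[\tau_1,\tau_3].
\end{gather*}
Adding the first two relations and subtracting the third, we get
\[
(Y_2-Y_1)(\tau_4)\approx-\kappa Z_4(\tau_2)-B_1[\tau_1,\tau_2]-B_2[\tau_2,\tau_3]+B_3[\tau_1,\tau_3].
\]
Furthermore, on $\Omega$,
\[
Z_4(\tau_2)\ge(\xi_4+Y_1)[\tau_1,\tau_2]\ge M:=(B_4-B_1)[\tau_1,\tau_2].
\]
Together with \eqref{G}, this shows that on $\Omega$
\[
G(Z(\tau_4))\le m+\Delta,\qquad\Delta=N-3\kappa M^++Cm^{1/4},
\]
where $N$ is a linear combination of Brownian increments between our stopping times.

We have $\E N=\E M=0$ and $\E N^2\le Cm$. Also $\E M^2\ge cm$ and $\E M^4\le Cm^2$, so H\"older's inequality gives $\E M^+\ge c\sqrt m$. Hence $\E\Delta\le-c\sqrt m$ and $\E\Delta^2\le Cm$. Therefore, for large $m$,
\begin{equation}\label{turn}
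\E|m+\Delta|^{3/2}\le m^{3/2}+\tfrac32m^{1/2}\E\Delta+Cm^{-1/2}\E\Delta^2\le m^{3/2}-cm .
\end{equation}

\emph{Step 3: the drift criterion.} Let $\Psi=G^{3/2}$ on $\mathcal C$ and $\Psi(z)=A|z|^{3/2}$ elsewhere, with $A$ large. For large $z\in\mathcal C$, take $\tau_z=\max(\tau_4,1)$. The event $\Omega^c$ contributes $o(1)$ by (F2), so \eqref{turn} gives the inequality of Lemma \ref{foster}.

Now let $z\notin\mathcal C$, with $n=|z|$ large. By Step 1, there is $T$ such that every fluid path from the unit sphere visits, during $[1,T]$, either the ball of radius $1/4$ or a point $mo$ with $1/4\le m\le C$. Let $\tau_z$ be the first time after $1$, capped at $Tn$, at which $Z$ lies in
\[
\{|z'|\le n/2\}\cup\big(\mathcal C\cap\{|z'|\le2Cn\}\big).
\]
By Lemma \ref{closed} and Gaussian estimates, this set is missed with probability at most $e^{-cn}$. For $A$ large, $\Psi\le\frac12An^{3/2}$ on this set. So $\E_z\Psi(Z(\tau_z))\le\frac12\Psi(z)+o(1)$, and Lemma \ref{foster} applies.
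\end{proof}

\subsection{Comparison with the literature}

The stationary LDP with rate $V^0$ was proved by Majewski \cite{Ma} for $M$-matrices. Dupuis and Ramanan \cite{DR} treated further cases with a Lipschitz Skorokhod map. The variational problem for $V^0$ was solved in the quadrant in \cite{ADH} and studied in the octant in \cite{LH}. Dai and Miyazawa \cite{DM} obtained exact asymptotics of the marginals for $d=2$. We know of no earlier stationary LDP that covers general completely-$\mathcal S$ matrices. Theorem \ref{adh} shows that, up to dimension three, the solutions of the variational problem are the true exponents.

Defining local costs by subadditivity, as in \eqref{LK}, is an idea of Dupuis and Ellis \cite{DE}, who treated queueing processes on a lattice. Ignatiouk-Robert \cite{Ig} gave the integral form of the rate function in that setting. For lattice processes it is also known that the general upper bound need not be sharp along an unstable interface; see \cite{AH}. The matrix \eqref{spiral} is due to Bernard and El Kharroubi \cite{BE}. The degree computation used for $d=3$ is standard in the theory of linear complementarity \cite{CPS}.

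If all fluid paths tend to $0$, the SRBM is positive recurrent \cite{DW} and has exponential moments \cite{BL}. Condition (c) in Theorem \ref{main} turns this sufficient condition for light tails into an exact criterion. The converse of the theorem of \cite{DW} holds for $d\le3$ \cite{BDH}, and Bramson \cite{Br} disproved it for $d\ge6$. Theorem \ref{heavy} disproves it in the two remaining dimensions. Gamarnik and Meyn \cite{GM} found heavy tails in a discrete multiclass network under a specially constructed policy.

Our results have three limits. When $\theta^*=0$, we obtain the decay rate and the lower bound, but not the upper bound for all closed sets. We have no closed form for $L_K$ in general. Finally, the theorems concern the Brownian model, and not the discrete networks that it approximates.

\section{Proof of the tail asymptotics}\label{s4}

\subsection{Steering the process}

\begin{lemma}\label{steer}
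There is $p_0>0$ such that, for all $K$, all $z\in E_K$ and $0<r\le1$,
\begin{equation}\label{inside}
\P^K_z\big(Z(r^2)\in z+rD\big)\ge p_0 .
\end{equation}
Let $z,z'\in E_K$ and $t\ge2$. With $\P_z^K$-probability at least $e^{-C(t+|z'-z|^2/t)}$, we have $Z(t)\in z'+D$ and
\[
\sup_{s\le t}\big|Z(s)-z-\tfrac st(z'-z)\big|\le C\big(1+|z'-z|/t\big).
\]
\end{lemma}

\begin{proof}
Consider the input $x(t)=t\1$. At almost every time, the set $J$ of vanishing coordinates in $K$ is empty, since otherwise $R_{JJ}\dot\eta_J=-\1$, contrary to (F3). So the only solution is $\phi(t)=z+t\1$.

By Lemma \ref{closed}, there is $\eps_0>0$ such that $\phi(1)\in z+D$ whenever the input stays within $\eps_0$ of $t\1$ on $[0,1]$. The constant is uniform in $z$. Indeed, coordinates outside $K$ can be translated, and by (F2) large coordinates in $K$ can be lowered to a fixed level without changing $\eta$. Brownian scaling now gives \eqref{inside}, as the rescaled drift $r\mu$ is bounded.

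For the second claim, use the first unit of time to reach $z+D$ in this way. Then require the increments of $X$ to follow, within $1/8$, the straight line from $Z(1)$ to $z'+\1$. No reflection occurs along this line. The Cameron--Martin formula gives the stated probability.
\end{proof}

\subsection{Local costs}

Lemma \ref{steer} with $t=2$ gives $L_K(v)\le C(1+|v|^2)$.

\begin{lemma}\label{holder}
For $v,w\in F_K$ and conjugate exponents $p,q>1$,
\[
L_K(v+w)\le pL_K(v)+\tfrac q2\|w\|^2 .
\]
In particular, $L_K$ is continuous.
\end{lemma}

\begin{proof}
Adding the drift $w\in F_K$ to $X$ simply adds $tw$ to $Z(t)$. By Girsanov's theorem and H\"older's inequality,
\[
\P^K_z\big(Z(t)\in D+tv\big)\le\P^K_z\big(Z(t)\in D+t(v+w)\big)^{1/p}e^{(q-1)\|w\|^2t/2}.
\]
Insert this in \eqref{LK} and use $p(q-1)=q$.
\end{proof}

\begin{lemma}\label{local}
Let $v\in F_K$ and $\eps>0$. There are $M,\delta>0$ such that, for all large $t$,
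\begin{align}
\inf_{z\in D}\P^K_z\Big(\sup_{s\le t}|Z(s)-sv|\le M\Big)&\ge e^{-t(L_K(v)+\eps)},\label{ll}\\
\sup_{z\in E_K,\,|z|\le\delta t}\P^K_z\big(|Z(t)-tv|\le\delta t\big)&\le e^{-t(L_K(v)-\eps)}.\label{lu}
\end{align}
\end{lemma}

\begin{proof}
Choose $t_0$ that attains the infimum in \eqref{LK} within $\eps/4$. By (F2), we may add the constraint $\sup_{s\le t_0}|Z(s)|\le M'$, with $M'$ large, at an extra cost of $\eps/4$. Repeating this event by the Markov property and translation invariance gives \eqref{ll}.

For \eqref{lu}, fix $\delta<1/2$ and let
\[
u(s,z)=\P^K_z\big(|Z(s)-tv|\le\delta t\big).
\]
Let $\sigma$ be the hitting time of $E^r=\{z:z_i\ge r/2\text{ for }i\in K\}$. By (F2), for small $\beta\le\delta$, the process moves by more than $\delta t$ during $[0,\beta t]$ with probability at most $Ce^{-c\delta^2t/\beta}$. By \eqref{inside},
\[
\P^K_z(\sigma>\beta t)\le(1-p_0)^{\lfloor\beta t/r^2\rfloor}.
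\]
Choose $\beta$, and then $r$, so that both bounds are below $e^{-tL_K(v)}$ for large $t$. For $|z|\le\delta t$, the strong Markov property gives
\[
u(t,z)\le2e^{-tL_K(v)}+\sup\{u(t-s,z'):s\le\delta t,\ z'\in E^r,\ |z'|\le2\delta t\}.
\]

In the interior of $E_K$ the process is a Brownian motion with drift. So there $u$ is a nonnegative solution of the corresponding heat equation, and the parabolic Harnack inequality \cite{Mo} applies. Use it once to pass from $z'$ to $z'+\1$ in unit time, with a constant $C_r$. Then use it $O(\delta t)$ times along the segment from $z'+\1$ to any $z''\in D$, with time steps in $[1,2]$ and bounded space steps. This segment stays at distance at least $3/4$ from the boundary. We obtain
\[
u(t-s,z')\le C_re^{C\delta t}\inf_{z''\in D}u(t+\delta t,z''),
\]
where $C$ does not depend on $r$ or $\delta$.

Put $t'=t+2\delta t$. By Lemma \ref{steer}, from any point within $\delta t$ of $tv$, the process reaches $D+t'v$ in time $\delta t$ with probability at least $e^{-C\delta t}$, where $C$ may now depend on $v$. Hence
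\[
e^{-C\delta t}\inf_{z''\in D}u(t+\delta t,z'')\le\inf_{z''\in D}\P^K_{z''}\big(Z(t')\in D+t'v\big)\le e^{-tL_K(v)},
\]
the last step by \eqref{LK}. Taking $\delta$ small proves \eqref{lu}.
\end{proof}

\subsection{Sample paths}

\begin{proof}[Proof of Theorem \ref{paths}]
By (F2), the paths $\bar Z^n$ are exponentially tight, uniformly over bounded values of $\bar Z^n(0)$. By \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}, the LDP therefore follows from the estimates
\begin{align}
\lim_{\delta\to0}\limsup_n\frac1n\log\sup_z\P_z\big(|\bar Z^n-\phi|_\infty\le\delta\big)&\le-I_T(\phi),\label{up}\\
\liminf_n\frac1n\log\P_{nz_n}\big(|\bar Z^n-\phi|_\infty<\delta\big)&\ge-I_T(\phi),\label{low}
\end{align}
where in \eqref{low} $\delta>0$ is arbitrary and $z_n\to\phi(0)$.

First, \eqref{up} holds with $I^0_T$ in place of $I_T$. Indeed, by Lemma \ref{closed}, the inputs that have a solution within $\delta$ of $\phi$ form a closed set. As $\delta\downarrow0$, these sets decrease to the set of inputs that have $\phi$ as a solution, and Schilder's theorem applies. By Lemma \ref{closed} again, $I_T^0(\phi)=\infty$ unless $\phi$ has a square integrable derivative. So we may assume that it has one.

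Let $\ell(t)=L_{K(\phi(t))}(\dot\phi(t))$, which is integrable, and fix $\eps\in(0,1/2)$. Almost every $t$ is a Lebesgue point of $\ell$ at which $v=\dot\phi(t)$ exists and belongs to $F_K$, where $K=K(\phi(t))$. Let $\delta_t\le\eps$ be given by Lemma \ref{local} for $K,v,\eps$. For all small $h$ and $0\le s\le h$, the points $\phi(t+s)$ and $\phi(t)+sv$ have positive coordinates outside $K$, and
\[
|\phi(t+s)-\phi(t)-sv|\le\delta_th/2,\qquad\Big|h\ell(t)-\int_t^{t+h}\ell\,\Big|\le\eps h .
\]
Vitali's covering theorem provides finitely many disjoint intervals $[t_k,t_k+h_k]\subset(0,T)$ of this kind, whose complement has measure at most $\eps$.

If $\delta$ is small, then on the event in \eqref{up} the SRBM coincides with the $K(\phi(t_k))$-network during the $k$th interval. The Markov property and \eqref{lu} bound the probability of this event by
\[
\exp\Big\{-n\sum_kh_k(\ell(t_k)-\eps)\Big\}.
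\]
Letting $\eps\to0$ gives \eqref{up}.

For \eqref{low}, call the intervals $[t_k,t_k+(1-\eps)h_k]$ \emph{legs}, and the remaining intervals of $[0,T]$ \emph{gaps}. Let $\psi$ be the continuous path which equals $\phi(t_k)+(t-t_k)\dot\phi(t_k)$ on the $k$th leg, is affine on each gap, and has the same endpoints as $\phi$. The gaps have total length at most $\eps(1+T)$, so $\psi\to\phi$ uniformly as $\eps\to0$.

The gap after the $k$th leg has length at least $\eps h_k$. At its left end $|\psi-\phi|\le\eps h_k$, and at its right end $\psi=\phi$. Therefore, on every gap,
\[
\int|\dot\psi|^2\le2\int(1+|\dot\phi|^2).
\]
On the gap before the $k$th leg, use Lemma \ref{steer} to reach $n\phi(t_k)+D$. On that leg, use \eqref{ll}. On the last gap, use Lemma \ref{steer} again. Then $\bar Z^n$ stays within $o(1)$ of $\psi$ with probability at least
\[
\exp\Big\{-n\Big(\sum_kh_k(\ell(t_k)+\eps)+C\int_{\rm gaps}(1+|\dot\phi|^2)+o(1)\Big)\Big\}.
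\]
Letting $\eps\to0$ gives \eqref{low}.

Together, \eqref{up} and \eqref{low} show that $I_T$ is lower semicontinuous, also when the initial point varies. Comparing \eqref{low} with the bound by $I^0_T$ gives $I_T\ge I_T^0$. By Lemma \ref{closed}, paths with bounded $I_T^0$ are equicontinuous. The compactness statement follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rigid}]
In the $J$-network started at $0$, the input $t(v-Ry)$ has only the solution $\phi(t)=tv$, by rigidity. Lemma \ref{closed} and Schilder's lower bound give, for every $\delta>0$,
\[
\liminf_{t\to\infty}\frac1t\log\P^J_0\big(|Z(t)-tv|\le\delta t\big)\ge-\tfrac12\|v-\mu-Ry\|^2 .
\]
By \eqref{lu}, $L_J(v)\le\frac12\|v-\mu-Ry\|^2$.

Now take a path $\phi(t)=z+tv$ with $K(\phi(t))=K$ on $[0,1]$. Its translates by $\eps\sum_{i\in K\setminus J}e_i$ have cost $L_J(v)$. Lower semicontinuity gives $L_K(v)\le L_J(v)$.
\end{proof}

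\subsection{Lower bound}

Let $\pi$ be stationary, and choose $M$ with $\pi(|z|\le M)>0$. For $O$ relatively open,
\[
\pi(nO)\ge\pi(|z|\le M)\inf_{|z|\le M}\P_z\big(\bar Z^n(T)\in O\big).
\]
Applying \eqref{low} to paths from $0$ to $O$ gives the lower bound in Theorem \ref{main}. With $O=\{|z|>1\}$, we get
\[
\liminf_{x\to\infty}\frac1x\log\pi(|z|>x)\ge-\theta^* .
\]
This proves the tail asymptotics when $\theta^*=0$. It also shows that (b) implies (a).

\subsection{Upper bound}

The following consequence of scale invariance takes the place of a Lyapunov function.

\begin{lemma}\label{strict}
If $T>0$, $I_T(\phi)=0$ and $V(\phi(T))>0$, then $V(\phi(T))<V(\phi(0))$.
\end{lemma}

\begin{proof}
Let $\rho(t)=1+\eps t$ and $s(t)=\int_0^t\rho$. Define $\psi$ by $\psi(s(t))=\rho(t)\phi(t)$. At time $s(t)$, this path lies on the same face as $\phi(t)$ and has velocity $\dot\phi(t)+\eps\phi(t)/\rho(t)$. Since $\phi(t)\in F_{K(\phi(t))}$, Lemma \ref{holder} with $p=q=2$ shows that $\psi$ costs $O(\eps^2)$. By \eqref{sub} and homogeneity,
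\[
(1+\eps T)V(\phi(T))\le V(\phi(0))+O(\eps^2).
\]
Take $\eps>0$ small.
\end{proof}

Assume $\theta^*>0$, so that the sublevel sets of $V$ are compact. Let
\[
g(n)=\pi(V\ge n),\qquad a=\liminf_{n\to\infty}\Big(-\frac1n\log g(n)\Big)\ge0 .
\]
We show that $a\ge1$. This gives the upper bound for closed sets, because $\pi(nF)\le g(n\inf_FV)$. It also completes the proof of the tail asymptotics.

Suppose that $a<1$. For $\delta\ge0$, define
\begin{gather*}
\Gamma_\delta=\{\phi:V(\phi(0))\le1+\delta,\ V(\phi(1))\ge1\},\\
a_\delta=\inf_{\phi\in\Gamma_\delta}\{aV(\phi(0))+I_1(\phi)\}.
\end{gather*}
By the compactness in Theorem \ref{paths}, the infimum is attained, and $a_\delta\to a_0$ as $\delta\downarrow0$. For $\phi\in\Gamma_0$, \eqref{sub} gives
\[
aV(\phi(0))+I_1(\phi)\ge a+(1-a)I_1(\phi).
\]
Lemma \ref{strict} shows that $I_1(\phi)>0$ on $\Gamma_0$. Hence $a_0>a$, and we can fix $\delta>0$ and $a'$ with $a<a'<a_\delta$.

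By \eqref{up} and the definition of $a$, the local upper estimate \eqref{up} holds for the stationary process with rate $aV(\phi(0))+I_1(\phi)$. By exponential tightness, $\P_\pi(\bar Z^n\in\Gamma_\delta)\le e^{-a'n}$ for large $n$. Stationarity now gives
\[
g(n)=\P_\pi\big(V(Z(n))\ge n\big)\le g((1+\delta)n)+e^{-a'n}.
\]
Iterate this inequality and use $g(\infty)=0$. For large $n$,
\[
g(n)\le\sum_{k\ge0}e^{-a'(1+\delta)^kn}\le2e^{-a'n},
\]
which contradicts the definition of $a$.

\subsection{Stability}

Assume (a). By Lemma \ref{strict} and compactness, there is $c>0$ such that every path of zero cost with $|\phi(0)|=1$ satisfies
\[
V(\phi(1))\le V(\phi(0))-2c .
\]
Since $V$ is nonincreasing along such paths, scaling gives (c). Next, \eqref{up} and exponential tightness, with the uniform integrability provided by (F2), give
\[
\E_zV\big(Z(|z|)\big)\le V(z)-c|z|\qquad\text{for large }|z| .
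\]
Lemma \ref{foster} yields a stationary distribution, and the upper bound gives (b).

Finally, assume (c). By compactness, there is $T_0$ such that every path of zero cost started in the unit ball meets the ball of radius $1/2$ by time $T_0$. By scaling, it reaches $0$ by time $2T_0$.

Suppose that $\theta^*=0$. Then there are paths from $0$ to the unit sphere, contained in the unit ball, whose costs tend to $0$. Keep the last $2T_0$ units of time of each; if a path is shorter, extend it forward at zero cost instead. A limit of these paths has zero cost, visits $0$, and later visits the unit sphere. Continue it at zero cost until it returns to $0$. Repeating the resulting loop forever contradicts (c). So (c) implies (a), and Theorem \ref{main} is proved. \qed

\section*{Appendix: the saturated networks}

In the $K$-network, $(Z_K,Y_K)$ is an SRBM with data $(\mu_K,\Sigma_{KK},R_{KK})$. Write
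\[
X_{K^c}=\Sigma_{K^cK}\Sigma_{KK}^{-1}X_K+X',
\]
where $X'$ is a Brownian motion independent of $X_K$. Existence follows from (F1), by taking $X'$ independent of $(Z_K,Y_K)$.

For uniqueness, consider any solution. Change the measure so as to add a deterministic time-dependent drift to $X'$. The pair $(Z_K,Y_K)$ remains an SRBM with the same data, so by (F1) its law does not change. The densities of these changes of measure span a dense subspace of the square integrable functionals of $X'$. Hence $X'$ is independent of $(Z_K,Y_K)$, and the law $\P^K_z$ is unique. Translation invariance along $F_K$ and the strong Markov property follow.

Lastly, stop the original SRBM when a coordinate outside $K$ first vanishes, and continue it as a $K$-network from its current position. The result is a $K$-network started at $z$. By uniqueness, the two stopped laws agree.

\end{document}
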